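\documentclass{amsart}
\usepackage{amssymb}

\title[Flat deformations of diagonal harmonics]{Flat deformations of harmonic
and diagonal harmonic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\bydef}{\stackrel{\mathrm{def}}{=}}

\begin{document}

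\begin{abstract}
We prove that the diagonal harmonics of the symmetric group deform flatly when
the polarized power sum operators are replaced by deformed Steenrod operators.
This settles the conjecture of Bergeron, Borie and Thi\'ery for $S_n$ in two
sets of variables. In one set of variables we prove the conjectures of Wood and
of Hivert and Thi\'ery, for all groups $G(m,p,n)$ and with an explicit monomial
basis, and we join the Steenrod and Dunkl deformations of harmonic polynomials
in one family. The main tool is a resolution whose terms do not depend on the
deformation parameter.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In this paper we show that the diagonal harmonics of the symmetric group $S_n$
belong to a flat family defined by explicit differential operators. For
$q\in\CC$ consider the operators
\begin{equation*}
\sum_{j=1}^n\bigl(1+qx_j\partial_{x_j}+qy_j\partial_{y_j}\bigr)\,
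\partial_{x_j}^{\,r}\partial_{y_j}^{\,s},\qquad r+s>0,
\end{equation*}
on $\CC[x_1,y_1,\dots,x_n,y_n]$. For $q=0$ their common kernel is the space of
diagonal harmonics. It was introduced by M.\,Haiman \cite{H94}, who later proved
that its dimension is $(n+1)^{n-1}$ \cite{H02}. Its elements not involving $y$
are the usual harmonic polynomials. Our main result is the following:
\emph{unless $q=-a/b$ with integers $1\le a\le n$ and $b\ge1$, the common kernel
is isomorphic to the space of diagonal harmonics as a bigraded $S_n$-module.}

Diagonal harmonics are tied to rational Cherednik algebras by the work of
I.\,Gordon \cite{Gor}. A.\,Berenstein and Yu.\,Burman \cite{BB} proposed to look
for canonical bases in modules over these algebras, and ultimately in the
diagonal harmonics, by placing the modules in flat families. Their families are
built from harmonic and quasiharmonic polynomials for Dunkl operators, in one set
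of variables. This leads to the question of which flat deformations the
harmonics, and above all the diagonal harmonics, possess. For the harmonics
themselves the Dunkl deformation is flat for a simple reason: for a regular
parameter the Dunkl operators are conjugate to partial derivatives \cite{DJO}.

The deformation above came from topology. R.\,Wood \cite{W97,W98} studied the
rational Steenrod algebra, generated by the vector fields
$\sum_jx_j^{k+1}\partial_{x_j}$ with $k\ge1$. He conjectured that its
coinvariants in $x_1\cdots x_n\QQ[x_1,\dots,x_n]$ form the regular representation
of $S_n$. F.\,Hivert and N.\,Thi\'ery \cite{HT} introduced the parameter $q$, for
which Wood's case is $q=1$. They conjectured that in one set of variables the
kernel is the graded regular representation whenever $q$ is not of the above form
$-a/b$. Partial results are in \cite{HT,BGW,DM}. F.\,Bergeron, N.\,Borie and
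N.\,Thi\'ery \cite{BBT} extended the conjecture, with $q$ formal, to several sets
of variables and to the groups $G(m,p,n)$. To our knowledge all three conjectures
were open. The difficulty is that for $q\ne0$ the operators do not commute. No
conjugation reduces them to the undeformed ones, the kernel is not stable under
derivatives, and semicontinuity gives only an upper bound for its generic
dimension.

We prove the first two conjectures, and the third one for all $G(m,p,n)$ in one
set of variables and for $S_n$ in two sets. In fact we deform in more directions,
allowing each summand of the operators its own weight. Even for $q=0$ this
extends Haiman's theorem: the weighted power sums $\sum_j\mu_jx_j^ry_j^s$
generate an ideal of codimension $(n+1)^{n-1}$ whenever no nonempty sum of the
$\mu_j$ vanishes.

The proof has three steps. First, a diagonal change of basis turns the adjoint
operators into divergences. After it, the sum of their images depends only on a
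module over the polynomial ring, and is the last boundary space of a complex
$K_\bullet$ whose terms do not depend on the parameters. Second, these terms are
projective over the polynomial ring in one set of variables. For two sets this
comes from Haiman's polygraph theorem \cite{H01}, the only deep result that the
proof of flatness uses. Third, $K_\bullet$ has contracting homotopies away from
the origin. We apply them only to polynomial elements, which is what gives the
precise set of excluded values and, in particular, allows $q=1$.

Several ideas are borrowed. For $q=0$ the complex $K_\bullet$ is modelled on the
Koszul resolution of the punctual Hilbert scheme in \cite{H02}. In one set of
variables it is a variant of the complexes of logarithmic forms used by
L.\,Solomon and H.\,Terao \cite{ST}. The third step adapts the acyclicity lemma
of \cite{PS}. In one set of variables the polynomial ring is also a tensor
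product of density modules over a Lie algebra of vector fields on the line.
B.\,Feigin and D.\,Fuchs \cite{FF} studied the homology of such products, and the
use of monomial ideals and Artin monomials in Section \ref{SSec:Basis} follows
their approach, although we do not use their results.

We do not construct a canonical basis of the diagonal harmonics. The conjecture
of \cite{BBT} remains open for three or more sets of variables, and in two sets
we treat only $S_n$. We also do not claim that flatness fails at every excluded
value of $q$.

The paper has the following structure. Section \ref{Sec:General} contains the
definitions (Section \ref{SSec:Defs}), the flatness theorem (Section
\ref{SSec:Flat}) and its proof (Section \ref{SSec:Res}). Section \ref{Sec:One}
treats one set of variables, where we find a monomial basis and make the
connection with Dunkl operators. Section \ref{Sec:App} is an appendix with the
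commutative algebra needed in Section \ref{SSec:Res}.

\section{Deformed harmonic elements: general case}\label{Sec:General}

\subsection{Definitions and notation}\label{SSec:Defs}

We write $\NN=\{0,1,2,\dots\}$ and $[n]=\{1,\dots,n\}$. Fix positive integers
$n,\ell,m$. Let $\PP$ be the ring of complex polynomials in the entries $x_{rj}$
of an $\ell\times n$ matrix. It is graded by $\NN^\ell$, according to the degrees
in the rows. For $d\in\NN^\ell$ put
\begin{equation*}
X_j^d=\prod_{r}x_{rj}^{d_r},\qquad
\partial_j^d=\prod_r\partial_{x_{rj}}^{\,d_r},\qquad |d|=\sum_rd_r .
\end{equation*}
The group $W=G(m,1,n)$ acts on $\PP$ by permuting the columns and multiplying
them by $m$-th roots of unity; for $m=1$ it is $S_n$. Let $\DD$ be the set of all
$d\in\NN^\ell$ such that $|d|$ is a positive multiple of $m$. The power sums
$\sum_jX_j^d$, $d\in\DD$, generate the algebra $\PP^W$.

A \emph{parameter} is a pair $c=(\mu,\bq)\in\CC^n\times\CC^\ell$. It defines
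commuting operators
\begin{equation*}
E_j=\sum_rq_rx_{rj}\partial_{x_{rj}},\qquad N_j=\mu_j+E_j\qquad(j\in[n]),
\end{equation*}
which are diagonal in the basis of monomials. With
$\langle\bq,d\rangle=\sum_rq_rd_r$ we have
$[N_i,X_j^d]=\delta_{ij}\langle\bq,d\rangle X_j^d$. For $d\in\DD$ define
\begin{equation*}
D_d=\sum_jN_j\partial_j^d,\qquad P_d=\sum_jX_j^dN_j .
\end{equation*}
Note that $[P_d,P_{d'}]=\langle\bq,d'-d\rangle P_{d+d'}$.

\begin{definition}
The spaces of \emph{$c$-harmonic} and of \emph{$c$-hit} polynomials are
\begin{equation*}
\HH^{(c)}\bydef\bigcap_{d\in\DD}\ker D_d,\qquad
I^{(c)}\bydef\sum_{d\in\DD}P_d\PP .
\end{equation*}
The parameter $c$ is \emph{regular} if
\begin{equation}\label{Eq:Regular}
\sum_{j\in A}\mu_j+\langle\bq,d\rangle\ne0
\quad\text{for all nonempty }A\subseteq[n]\text{ and all }d\in\NN^\ell .
\end{equation}
\end{definition}

If all $\mu_j$ are equal to $1$ and all $q_r$ are equal to a number $q$, we write
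$\HH^{(q)}$ and $I^{(q)}$. These are the spaces of \cite{HT,BBT}. This parameter
is regular exactly when $q$ is not of the form $-a/b$ with integers $1\le a\le n$
and $b\ge1$. In particular $q=0$ is regular. The space $I^{(0)}$ is the ideal
generated by the invariants of positive degree, and $\HH^{(0)}$ is the space of
ordinary ($\ell=1$) or diagonal ($\ell=2$) harmonics.

\begin{proposition}\label{Pr:Dual}
The Hilbert series of $\HH^{(c)}$ and $\PP/I^{(c)}$ are equal. If all $\mu_j$ are
equal, then both spaces are graded $W$-modules, and the graded trace of
$\gamma\in W$ on the first is the graded trace of the transposed matrix
$\gamma^T\in W$ on the second.
\end{proposition}

\begin{proof}
The bilinear form $(f(\partial)g)(0)$ is symmetric, and non-degenerate on each
homogeneous component of $\PP$. The operator $N_j$ is self-adjoint,
$\partial_j^d$ is adjoint to $X_j^d$, and $\gamma$ is adjoint to $\gamma^T$.
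Hence $D_d$ is adjoint to $P_d$, and $\HH^{(c)}$ is the orthogonal complement of
$I^{(c)}$. If all $\mu_j$ are equal, $D_d$ and $P_d$ commute with $W$.
\end{proof}

\begin{example}
Let $\ell=m=1$. For $n=3$ the polynomial
\begin{equation*}
f=(x_1-x_2)\bigl(x_1+x_2-2(1+q)x_3\bigr)
\end{equation*}
lies in $\HH^{(q)}$, while $D_1(\partial f/\partial x_1)=-2q$. For $n=2$ and
$q=-1$ the polynomial $x_1^2-x_2^2$ lies in $\HH^{(q)}$, although $\HH^{(0)}$ has
no elements of degree $2$. So some values of $q$ must be excluded.
\end{example}

\subsection{Flat deformations}\label{SSec:Flat}

\begin{theorem}\label{Th:Flat}
Suppose that either $\ell=1$, or $\ell=2$ and $m=1$. For every regular parameter
$c$ the following is true:
\begin{enumerate}
\item The spaces $\HH^{(c)}$ and $\HH^{(0)}$ have the same $\NN^\ell$-graded
Hilbert series. In particular, $\dim\HH^{(c)}$ equals $m^nn!$ for $\ell=1$ and
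$(n+1)^{n-1}$ for $\ell=2$.
\item If all $\mu_j$ are equal, then $\HH^{(c)}\cong\HH^{(0)}$ as
$\NN^\ell$-graded $W$-modules.
\end{enumerate}
\end{theorem}

The two values of $\dim\HH^{(0)}$ are the theorems of Chevalley \cite{Chev} and
Haiman \cite{H02}. Theorem \ref{Th:Flat} is proved in Section \ref{SSec:Res}. We
first record its consequences.

\begin{corollary}\label{Cr:BBT}
Let $W=S_n$, and let $q$ be either a formal variable or a complex number not of
the form $-a/b$ with $1\le a\le n$, $b\ge1$. For $\ell\le2$ the
$S_n\times GL_\ell$-modules $\HH^{(q)}$ and $\HH^{(0)}$ are isomorphic. For
arbitrary $\ell$, they contain with the same multiplicity each irreducible
$S_n\times GL_\ell$-module whose highest weight has at most two nonzero parts.
\end{corollary}

\begin{proof}
The operators are defined over $\QQ(q)$, so a formal $q$ can be replaced by a
transcendental number. The group $GL_\ell$ commutes with the $N_j$ and preserves
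the span of the $D_d$. Hence $\HH^{(q)}$ is a polynomial $GL_\ell$-module, whose
weights are given by the grading, and the first assertion follows from Theorem
\ref{Th:Flat}. For $\ell>2$ the sum of the components of degrees
$(d_1,d_2,0,\dots,0)$ is the corresponding space for $\ell=2$. These components
determine the multiplicities in the second assertion.
\end{proof}

For $\ell=1$ this is the conjecture of Hivert and Thi\'ery, and for $\ell=2$ it is
the conjecture of Bergeron, Borie and Thi\'ery for $S_n$. When $\bq=0$ the space
$I^{(c)}$ is an ideal, and we obtain a flat family of algebras.

\begin{corollary}\label{Cr:Weights}
Let $\mu\in\CC^n$, and consider the quotient of $\CC[x_1,y_1,\dots,x_n,y_n]$ by
the ideal generated by all $\sum_j\mu_jx_j^ry_j^s$ with $r+s>0$. It is
finite-dimensional if and only if $\sum_{j\in A}\mu_j\ne0$ for all nonempty
$A\subseteq[n]$. In that case it has the bigraded Hilbert series of the diagonal
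harmonics.
\end{corollary}

\begin{proof}
The stated condition says that $(\mu,0)$ is regular. If it fails for $A$, then the
generators vanish on the plane on which the points $(x_j,y_j)$, $j\in A$, coincide
and all the other points are zero.
\end{proof}

For one set of variables, algebras generated by weighted power sums are studied in
\cite{ER}, partly by means of rational Cherednik algebras.

\subsection{A resolution independent of the parameter}\label{SSec:Res}

Let $\widetilde K=\PP\otimes\Lambda(\eps_1,\dots,\eps_n)$, and let $\iota_j$ be the
contraction with $\iota_j(\eps_i)=\delta_{ij}$. We denote an element of
$\widetilde K$ and the operator of left multiplication by it by the same letter.
Operators on $\PP$ act on the first tensor factor. As the $N_j$ commute, the
operator
\begin{equation*}
\delta\bydef\sum_jN_j\iota_j
\end{equation*}
satisfies $\delta^2=0$. Put
\begin{equation*}
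b_d\bydef\sum_jX_j^d\eps_j\qquad(d\in\DD),
\end{equation*}
and let $K=\bigoplus_{k=0}^nK_k$ be the $\PP$-subalgebra of $\widetilde K$ generated
by the $b_d$. Here $k$ is the exterior degree, so $K_0=\PP$.

Give the $\eps_j$ degree $0\in\NN^\ell$, and let $W$ act on them by permutations.
Then the $b_d$ are homogeneous and invariant. So each $K_k$ is an
$\NN^\ell$-graded $W$-module with finite-dimensional components, and it does not
depend on $c$. The differential $\delta$ preserves the $\NN^\ell$-degree, and it
commutes with $W$ if all $\mu_j$ are equal. Finally, put
$\Theta\bydef N_1N_2\cdots N_n$. For regular $c$ this operator is invertible on
$\PP$, by \eqref{Eq:Regular} for one-element sets $A$.

\begin{theorem}\label{Th:Res}
Under the assumptions of Theorem \ref{Th:Flat} there is an exact sequence
\begin{equation*}
0\to K_n\xrightarrow{\ \delta\ }\cdots\xrightarrow{\ \delta\ }K_1
\xrightarrow{\ \delta\ }K_0\xrightarrow{\ \Theta^{-1}\ }\PP/I^{(c)}\to0 .
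\end{equation*}
\end{theorem}

The proof rests on three lemmas, which hold for all $\ell$ and $m$, and on
Proposition \ref{Pr:Proj} below.

\begin{lemma}\label{Lm:Theta}
If $\Theta$ is invertible on $\PP$, then $\Theta(I^{(c)})=\delta(K_1)$.
\end{lemma}

\begin{proof}
The space $K_1$ is spanned by the elements $fb_d$ with $f\in\PP$, and
$\delta(fb_d)=\sum_jN_j(X_j^df)$. Since $N_i$ commutes with $X_j^d$ for $i\ne j$,
\begin{equation*}
\Theta P_d=\sum_jN_jX_j^dN_j\prod_{i\ne j}N_i=\Bigl(\sum_jN_jX_j^d\Bigr)\Theta .
\end{equation*}
Thus $\Theta(P_df)=\delta\bigl(\Theta(f)b_d\bigr)$, and $\Theta(f)$ runs over all
of $\PP$.
\end{proof}

The differential $\delta$ is not $\PP$-linear. But it is a differential operator,
so it extends to $\widetilde K[1/g]$ for every nonzero $g\in\PP$.

\begin{lemma}\label{Lm:Sub}
The subspaces $K\subset\widetilde K$ and $K[1/g]\subset\widetilde K[1/g]$ are stable
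under $\delta$.
\end{lemma}

\begin{proof}
For $i\ne j$ the operators $N_i\iota_i$ and $X_j^d\eps_j$ anticommute. Using
$\iota_j\eps_j=1-\eps_j\iota_j$ we get
\begin{align*}
\delta b_d+b_d\delta&=\sum_j\bigl(X_j^dN_j+\langle\bq,d\rangle X_j^d\iota_j\eps_j\bigr)\\
&=\sum_j\bigl(\mu_j+\langle\bq,d\rangle\bigr)X_j^d
+\sum_jX_j^d\bigl(E_j-\langle\bq,d\rangle\eps_j\iota_j\bigr).
\end{align*}
In the last line the first sum is multiplication by a polynomial. The second is an
even derivation of $\widetilde K$, which preserves $\PP$ and takes $b_{d'}$ to
$\langle\bq,d'-d\rangle b_{d+d'}$. So $\delta b_d+b_d\delta$ preserves $K$. Since
$K_k=\sum_db_dK_{k-1}$ and $\delta K_0=0$, induction on $k$ gives
$\delta K_k\subseteq K_{k-1}$.

For $f\in\PP[1/g]$ and $\omega\in K$ we have
\begin{equation*}
\delta(f\omega)=f\,\delta\omega+\sum_jE_j(f)\,\iota_j\omega .
\end{equation*}
The operator $\sum_jE_j(f)\iota_j$ is a $\PP[1/g]$-linear odd derivation, and it takes
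each $b_d$ into $\PP[1/g]$. Therefore it preserves $K[1/g]$.
\end{proof}

Write $y_j=x_{\ell j}$ for the variables of the last row, and
$\CC[y]=\CC[y_1,\dots,y_n]$. For a nonempty subset $A\subseteq[n]$ put
\begin{equation*}
\eps_A=\sum_{j\in A}\eps_j,\qquad N_A=\sum_{j\in A}N_j,\qquad
g_A=\prod_{i\in A}\Bigl(y_i^m\prod_{j\notin A}(y_i^m-y_j^m)\Bigr).
\end{equation*}

\begin{lemma}\label{Lm:Homotopy}
The following is true:
\begin{enumerate}
\item $\delta\eps_A+\eps_A\delta=N_A$.
\item $g_A\eps_A\in K_1$.
\item The only common zero in $\CC^n$ of the polynomials $g_A\in\CC[y]$ is the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is immediate. For the second, note that $g_A$ is, up to sign,
the resultant of
\begin{equation*}
u(t)=\prod_{i\in A}(t-y_i^m)\quad\text{and}\quad v(t)=t\prod_{j\notin A}(t-y_j^m).
\end{equation*}
So $g_A=\alpha u+\beta v$ with $\alpha,\beta\in\CC[y][t]$. At $t=y_j^m$ the
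polynomial $\beta v$ takes the value $g_A$ if $j\in A$, and $0$ otherwise. It has no
constant term. Hence $g_A\eps_A=\sum_j(\beta v)(y_j^m)\,\eps_j$ is a
$\CC[y]$-linear combination of the elements $b_{(0,\dots,0,km)}$ with $k\ge1$.

Every $g_A$ vanishes at the origin. At any other point, $g_A\ne0$ for
$A=\{i\mid y_i\ne0\}$.
\end{proof}

\begin{proposition}\label{Pr:Proj}
If $\ell=1$, or if $\ell=2$ and $m=1$, then every $K_k$ is a projective
$\CC[y]$-module.
\end{proposition}

\begin{proof}
Let $\ell=1$, so that $\PP=\CC[y]$. Division of $t^k$ by $t\prod_j(t-y_j^m)$ shows
that each $b_{km}$ is a $\PP$-linear combination of $b_m,b_{2m},\dots,b_{nm}$. These
$n$ elements are linearly independent over the field of fractions of $\PP$, by the
Vandermonde determinant. So $K$ is the exterior algebra of a free $\PP$-module. The
case $\ell=2$, $m=1$ is proved in Section \ref{SSec:Poly}.
\end{proof}

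\begin{proof}[Proof of Theorem \ref{Th:Res}]
By Lemmas \ref{Lm:Theta} and \ref{Lm:Sub}, it remains to show that $H_k(K)=0$ for
$k>0$. For a collection $\sigma$ of nonempty subsets of $[n]$ put
$g_\sigma=\prod_{A\in\sigma}g_A$ and
\begin{equation*}
K^\sigma\bydef\widetilde K\cap K[1/g_\sigma]\ \subset\ \widetilde K[1/g_\sigma].
\end{equation*}
This is a subalgebra, and a subcomplex by Lemma \ref{Lm:Sub}. We have
$K^\varnothing=K$, and $K^\sigma\subseteq K^\tau$ whenever $\sigma\subseteq\tau$.

We claim that $K^\sigma$ is exact in all degrees if $\sigma\ne\varnothing$. Choose
$A\in\sigma$. By assertion (2) of Lemma \ref{Lm:Homotopy} we have
$\eps_A\in K^\sigma$. By assertion (1), the operator $N_A$ therefore preserves
$K^\sigma$ and is homotopic to zero on it. The elements of $K^\sigma$ have
polynomial coefficients. On $\widetilde K$ the operator $N_A$ is diagonalizable, and
its eigenvalues are the nonzero numbers \eqref{Eq:Regular}. So $N_A$ is bijective on
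every invariant subspace of $\widetilde K$, in particular on $K^\sigma$. An
automorphism of a complex can be homotopic to zero only if the complex is exact,
which proves the claim.

By the claim, Proposition \ref{Pr:Proj} and assertion (3) of Lemma
\ref{Lm:Homotopy}, all the hypotheses of Lemma \ref{Lm:Acyclic} hold. That lemma
gives $H_k(K)=0$ for $k>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Flat}]
All maps in Theorem \ref{Th:Res} preserve the $\NN^\ell$-degree. So the Hilbert
series of $\PP/I^{(c)}$ is the alternating sum of the Hilbert series of the $K_k$,
and it is the same for all regular $c$. If all $\mu_j$ are equal, the maps also
commute with $W$, and the same holds for graded characters. Since $q=0$ is regular,
Proposition \ref{Pr:Dual} completes the proof.
\end{proof}

\begin{remark}
The restriction on $\ell$ and $m$ entered only through Proposition \ref{Pr:Proj}.
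Hence $\HH^{(c)}$ and $\HH^{(0)}$ have the same Hilbert series for all regular $c$,
and the same graded character if the $\mu_j$ are equal, for any $n,\ell,m$ for which
the $K_k$ are projective over $\CC[y]$.
\end{remark}

\section{Deformed harmonic elements: one set of variables}\label{Sec:One}

In this section $\ell=1$ and $\PP=\CC[x_1,\dots,x_n]$. We write $q$ for the only
component of $\bq$, and $\pi=x_1x_2\cdots x_n$.

\subsection{Summary of main results}

\begin{itemize}
\item Theorem \ref{Th:Basis} extends flatness to all groups $G(m,p,n)$ and to the
values $q=-a/b<-1$. It also gives a monomial basis that does not depend on $q$.
\item Corollary \ref{Cr:Wood} is Wood's conjecture.
\item Theorem \ref{Th:Dunkl} places the Dunkl harmonics of \cite{BB} and the
harmonics of \cite{HT} in one family with two parameters.
\end{itemize}

\subsection{A monomial basis}\label{SSec:Basis}

For $1\le r\le m$ let $\BB_n(r)$ be the set of monomials
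$x_1^{a_1}\cdots x_n^{a_n}$ for which there is an index $j$ such that
\begin{equation*}
a_i<im\ \ (i<j),\qquad a_j<r,\qquad r\le a_i<r+(i-1)m\ \ (i>j).
\end{equation*}
This $j$ is the last index with $a_j<r$, so it is unique, and
\begin{equation}\label{Eq:Count}
|\BB_n(r)|=r\,m^{n-1}n! .
\end{equation}
The set $\BB_n\bydef\BB_n(m)$ consists of the \emph{Artin monomials}, those with
$a_i<im$ for all $i$. We also put $\BB_0=\{1\}$.

Let $p$ divide $m$. The invariants of $G(m,p,n)$ are generated by the power sums of
degrees divisible by $m$ and by $\pi^{m/p}$. Following \cite{BBT}, define the
$q$-harmonics of this group by
\begin{equation*}
\HH^{(q)}_{m,p}\bydef\HH^{(q)}\cap\ker\,(\partial_{x_1}\cdots\partial_{x_n})^{m/p}.
\end{equation*}
Put $\Sigma_n\bydef\{-a/b\mid a,b\in\NN,\ 1\le a\le n,\ a\le b\}$.

\begin{theorem}\label{Th:Basis}
For every $q\in\CC\setminus\Sigma_n$ the following is true:
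\begin{enumerate}
\item The Artin monomials form a basis of $\PP/I^{(q)}$. More generally, $\BB_n(r)$
is a basis of $\PP/(I^{(q)}+\pi^r\PP)$ for $1\le r\le m$.
\item The graded $G(m,p,n)$-modules $\HH^{(q)}_{m,p}$ and $\HH^{(0)}_{m,p}$ are
isomorphic. In particular, $\HH^{(q)}_{m,p}$ is the regular representation.
\end{enumerate}
\end{theorem}

The proof is an induction in which the weights $\mu_j$ do not stay equal. Call
$c=(\mu,q)$ \emph{admissible} if
\begin{equation*}
\mu_j+qb\ne0\quad(j\in[n],\ b\in\NN),\qquad
\sum_{j\in A}\mu_j+qb\ne0\quad(\varnothing\ne A\subseteq[n],\ b\in\NN,\ b\ge|A|).
\end{equation*}
The parameter with all $\mu_j=1$ is admissible exactly when $q\notin\Sigma_n$. A
parameter remains admissible if we delete a variable, or if we add $q$ to one of the
$\mu_j$.

\begin{lemma}\label{Lm:Top}
If $c$ is admissible, then $\pi^m\PP\subseteq I^{(c)}$.
\end{lemma}

\begin{proof}
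We have $g_{[n]}=\pi^m$. By Lemma \ref{Lm:Homotopy}, for every monomial $f$ the space
$\delta(K_1)$ contains
\begin{equation*}
\delta\bigl(f\pi^m\eps_{[n]}\bigr)=\Bigl(\sum_j\mu_j+q\deg(f\pi^m)\Bigr)f\pi^m .
\end{equation*}
The coefficient is nonzero because $\deg(f\pi^m)\ge n$. The operator $\Theta$
multiplies every monomial by a nonzero number, so Lemma \ref{Lm:Theta} gives
$f\pi^m\in I^{(c)}$.
\end{proof}

\begin{lemma}\label{Lm:Span}
If $c$ is admissible and $1\le r\le m$, then $\BB_n(r)$ spans
$\PP/(I^{(c)}+\pi^r\PP)$. In particular, $\BB_n$ spans $\PP/I^{(c)}$.
\end{lemma}

\begin{proof}
The second assertion follows from the first and Lemma \ref{Lm:Top}, and it is trivial
for $n=0$. We use induction on $n$.

For a monomial $M=\prod_ix_i^{s_i}$ the ideal $M\PP$ is stable under the operators
$P_d$. The bijection $f\mapsto Mf$ identifies their action on $M\PP$ with the action on
$\PP$ for the weights $\mu_i+qs_i$. The summand $x_j^dN_j$ of $P_d$ maps $M\PP$ into
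$Mx_j\PP$. Hence $M\PP/Mx_j\PP$ is identified with the polynomial ring in the $n-1$
variables $x_i$, $i\ne j$, with the admissible weights $\mu_i+qs_i$. By induction,
$M\PP$ is spanned modulo $I^{(c)}+Mx_j\PP$ by the products of $M$ with the Artin
monomials in these $n-1$ variables.

Apply this to the monomials
\begin{equation*}
M_{j,s}=x_j^s\prod_{i>j}x_i^r\qquad(j=n,n-1,\dots,1;\ \ s=0,1,\dots,r-1),
\end{equation*}
in the indicated order. The first of them is $1$. The product $M_{j,s}x_j$ is the next
monomial of the list, or $\pi^r$ if $M_{j,s}$ is the last. The spanning monomials
obtained from $M_{j,s}$ are exactly the elements of $\BB_n(r)$ with index $j$ and with
$a_j=s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Basis}]
In each degree, $I^{(c)}$ is the image of a linear map that depends polynomially on
$c$. Its dimension is thus maximal on a nonempty Zariski open set of parameters, and
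this set contains regular ones. By Theorem \ref{Th:Flat} and Proposition
\ref{Pr:Dual} we get $\dim\PP/I^{(c)}\ge m^nn!$ for every $c$. Together with Lemma
\ref{Lm:Span} and \eqref{Eq:Count}, this shows that $\BB_n$ is a basis of
$\PP/I^{(q)}$.

Let $r<m$. Apply Lemma \ref{Lm:Span} to $\pi^r\PP$, that is, to the weights $1+qr$,
with $m-r$ in place of $r$. Since $\pi^m\PP\subseteq I^{(q)}$, we find that
$\pi^r\BB_n(m-r)$ spans the image of $\pi^r\PP$ in $\PP/I^{(q)}$. So
$\BB_n(r)\cup\pi^r\BB_n(m-r)$ spans $\PP/I^{(q)}$. By \eqref{Eq:Count} this set has
$m^nn!$ elements, hence it is a basis. Assertion (1) follows.

Now take $r=m/p$. By assertion (1), each homogeneous component of $I^{(q)}+\pi^r\PP$
has constant dimension on $\CC\setminus\Sigma_n$. As in Proposition \ref{Pr:Dual}, its
orthogonal complement is the corresponding component of $\HH^{(q)}_{m,p}$. The latter
therefore depends continuously on $q$. The trace of a group element on it is continuous
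and takes finitely many values. The set $\CC\setminus\Sigma_n$ is connected, since
$\Sigma_n$ is countable, and it contains $0$. This proves assertion (2).
\end{proof}

\begin{corollary}\label{Cr:Wood}
The quotient of $x_1\cdots x_n\QQ[x_1,\dots,x_n]$ by the sum of the images of the
operators $\sum_jx_j^{k+1}\partial_{x_j}$, $k\ge1$, has a basis formed by the monomials
$x_1^{a_1}\cdots x_n^{a_n}$ with $1\le a_i\le i$. As a graded $S_n$-module, it is the
coinvariant algebra with degrees shifted by $n$.
\end{corollary}

\begin{proof}
For $m=1$ and $q=1$ we have $\sum_jx_j^{k+1}\partial_{x_j}(\pi f)=\pi P_k(f)$. All the
maps are defined over $\QQ$, so Theorem \ref{Th:Basis} applies.
\end{proof}

\subsection{Dunkl operators}\label{SSec:Dunkl}

Let $m=1$, and let $s_{ij}\in S_n$ be the transpositions. For $\kappa\in\CC$ the Dunkl
operators are
\begin{equation*}
\nabla_j=\partial_{x_j}-\kappa\sum_{i\ne j}\frac{1}{x_j-x_i}(1-s_{ij}).
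\end{equation*}
They commute, and $(f(\nabla)g)(0)$ is a symmetric $S_n$-invariant form on $\PP$ for
which $\nabla_j$ is adjoint to $x_j$. We assume that this form is non-degenerate, which
excludes only a discrete set of positive rational $\kappa$ \cite{DJO}. Define
\begin{equation*}
\HH^{(\kappa,q)}\bydef\bigcap_{k\ge1}\ker\sum_j\nabla_j^k\,(1-q+q\nabla_jx_j).
\end{equation*}
For $q=0$ this is the space of $(S_n,\kappa)$-harmonic elements of \cite{BB}. For
$\kappa=0$ the operators are $\sum_j\partial_{x_j}^kN_j$, and
$\Theta\sum_j\partial_{x_j}^kN_j=D_k\Theta$. So in that case the space is
$\Theta^{-1}\HH^{(q)}$, provided that $\Theta$ is invertible.

\begin{theorem}\label{Th:Dunkl}
For each $\kappa$ as above and all $q$ outside a countable subset of
$\CC\setminus\{0\}$, the space $\HH^{(\kappa,q)}$ is isomorphic to $\HH^{(0)}$ as a
graded $S_n$-module.
\end{theorem}

Put $p_k=\sum_jx_j^k$ and $L_k=\sum_j\nabla_jx_j^{k+1}$. The adjoints of the operators
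defining $\HH^{(\kappa,q)}$ are
\begin{equation*}
R_k\bydef\sum_j(1-q+q\nabla_jx_j)\,x_j^k=(1-q)p_k+qL_k .
\end{equation*}
Commutation relations of the following kind are known, see \cite{BV}; we include a
proof.

\begin{lemma}\label{Lm:Witt}
One has $[R_k,R_l]=q(l-k)R_{k+l}$.
\end{lemma}

\begin{proof}
Since $[\nabla_j,p_l]=lx_j^{l-1}$, we have $[L_k,p_l]=lp_{k+l}$. It remains to prove
that $[L_k,L_l]=(l-k)L_{k+l}$. Combining the terms $(i,j)$ and $(j,i)$ gives
$L_k=L_k^0-\kappa H_k$, where
\begin{equation*}
L_k^0=\sum_j\partial_{x_j}x_j^{k+1},\qquad H_k=\sum_{i<j}h_k^{ij}(1+s_{ij}),\qquad
h_k^{ij}=\frac{x_i^{k+1}-x_j^{k+1}}{x_i-x_j}.
\end{equation*}
The vector fields $\xi_k=\sum_jx_j^{k+1}\partial_{x_j}$ and the operators $L_k^0$ satisfy
the required relations and commute with $S_n$. Moreover $L_k^0-\xi_k$ is a symmetric
polynomial, and $h_k^{ij}=\xi_k\log(x_i-x_j)$. Hence
\begin{equation*}
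[L_k^0,H_l]-[L_l^0,H_k]=\sum_{i<j}\bigl(\xi_kh_l^{ij}-\xi_lh_k^{ij}\bigr)(1+s_{ij})
=(l-k)H_{k+l}.
\end{equation*}

Finally we check that $[H_k,H_l]=0$. The polynomial $\sum_{i<j}h_k^{ij}$ is symmetric,
and the terms $h_k^{ij}s_{ij}$ and $h_l^{ab}s_{ab}$ commute if the two pairs are equal
or disjoint. So only $3$-cycles can occur in the commutator. The coefficient of a
$3$-cycle on $\{1,2,3\}$ is, up to sign, the determinant with rows
$(h_e^{12},h_e^{23},h_e^{13})$ for $e=0,k,l$, where $h_0^{ij}=1$. Each row is orthogonal
to $(x_1-x_2,\,x_2-x_3,\,x_3-x_1)$, so the determinant vanishes. The other triples are
treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Dunkl}]
For each $k\ge1$ there are homogeneous symmetric polynomials $u_{k1},\dots,u_{kn}$ such
that $x_j^k=\sum_{i=1}^nu_{ki}x_j^i$ for all $j$. Then $R_kf=\sum_iR_i(u_{ki}f)$.
Consider the maps
\begin{equation*}
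\bigoplus_{1\le k<l\le n}\PP e_{kl}\xrightarrow{\ \psi_q\ }
\bigoplus_{k=1}^n\PP e_k\xrightarrow{\ \varphi_q\ }\PP
\end{equation*}
given by $\varphi_q(fe_k)=R_kf$ and
\begin{equation*}
\psi_q(fe_{kl})=(R_lf)e_k-(R_kf)e_l-q(l-k)\sum_i(u_{k+l,i}f)\,e_i .
\end{equation*}
They commute with $S_n$, and preserve degrees if $\deg e_k=k$ and $\deg e_{kl}=k+l$. The
image of $\varphi_q$ is $\sum_{k\ge1}R_k\PP$, and $\varphi_q\psi_q=0$ by Lemma
\ref{Lm:Witt}. For $q=0$ this is a part of the Koszul complex of the regular sequence
$p_1,\dots,p_n$, so it is exact in the middle.

Fix a degree and an isotypic component. For all but finitely many $q$, the ranks of
$\varphi_q$ and $\psi_q$ on it are at least their values at $q=0$. Their sum never
exceeds the dimension of the middle term, and it attains this dimension at $q=0$. So
both ranks keep their values. Thus, outside a countable set of nonzero $q$, the cokernel
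of $\varphi_q$ has the graded character of the coinvariant algebra. This cokernel is
dual to $\HH^{(\kappa,q)}$.
\end{proof}

\section{Appendix: polygraphs and an acyclicity lemma}\label{Sec:App}

\subsection{Polygraphs}\label{SSec:Poly}

Consider $n+1$ points $X_j=(x_j,y_j)$, $0\le j\le n$, and $k$ further points
$Y_1,\dots,Y_k$ of $\CC^2$. Each map $f:[k]\to\{0,\dots,n\}$ defines a linear subspace of
$(\CC^2)^{n+1+k}$ by the equations $Y_i=X_{f(i)}$. The reduced union of these subspaces
is called a \emph{polygraph}. Denote its coordinate ring by $R$.

\begin{theorem}[{\cite[Theorem 4]{H01}}]\label{Th:Poly}
The ring $R$ is a free $\CC[y_0,y_1,\dots,y_n]$-module.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{Pr:Proj} for $\ell=2$, $m=1$]
The polygraph is invariant under simultaneous translations of all the points. Pass to
the coordinates $X_0$, $X_j-X_0$ and $Y_i-X_0$. Then $R=\CC[x_0,y_0]\otimes R'$, where
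$R'$ is the coordinate ring of the reduced slice $X_0=0$. By Theorem \ref{Th:Poly}, the
module $R/y_0R=\CC[x_0]\otimes R'$ is free over $\CC[y]=\CC[y_1,\dots,y_n]$. So its
direct summand $R'$ is projective. We show that $K_k$ is a direct summand of $R'$ as a
$\PP$-module.

Restriction to the irreducible components embeds $R'$ in the module of all $\PP$-valued
functions of the map $f$. The image is the $\PP$-span of the functions
\begin{equation*}
F_{d^1,\dots,d^k}(f)=X_{f(1)}^{d^1}\cdots X_{f(k)}^{d^k}\qquad(d^1,\dots,d^k\in\NN^2),
\end{equation*}
where $X_0=0$ and $X_0^0=1$. Let $\rho_i$ be the $\PP$-linear operator on functions that
replaces the argument $f(i)$ by $0$. It fixes $F_{d^1,\dots,d^k}$ if $d^i=0$, and kills
it otherwise. Hence $\prod_i(1-\rho_i)$ projects $R'$ onto the span $R''$ of those
$F_{d^1,\dots,d^k}$ for which all $d^i$ are nonzero. Functions in $R''$ vanish unless $f$
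takes its values in $[n]$.

The group $S_k$ acts on $R''$ by permuting the arguments of $f$. Antisymmetrization
projects $R''$ onto the $\PP$-span of the functions
$f\mapsto\det\bigl(X_{f(i)}^{d^j}\bigr)_{i,j\in[k]}$. For $f(1)<\dots<f(k)$ this
determinant is the coefficient of $\eps_{f(1)}\cdots\eps_{f(k)}$ in
$b_{d^1}\cdots b_{d^k}$. So the image of the projection is isomorphic to $K_k$.
\end{proof}

\subsection{An acyclicity lemma}

Let $(g_A)$ be a finite family of nonzero elements of $\CC[y]=\CC[y_1,\dots,y_n]$ whose
only common zero is the origin. For a set $\sigma$ of indices put
$g_\sigma=\prod_{A\in\sigma}g_A$.

\begin{lemma}\label{Lm:Acyclic}
Let $K=(K_n\to\dots\to K_0)$ be a complex of vector spaces whose terms are projective
$\CC[y]$-modules. Suppose that the differential extends to all the localizations
$K[1/g_\sigma]$, making them complexes compatibly with the inclusions among them. Suppose
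also that there are subcomplexes $K^\sigma\subseteq K[1/g_\sigma]$ such that
\begin{enumerate}
\item $K^\varnothing=K$, and $K^\sigma\subseteq K^\tau$ whenever $\sigma\subseteq\tau$;
\item $K^\sigma$ is exact for $\sigma\ne\varnothing$.
\end{enumerate}
Then $H_k(K)=0$ for all $k>0$.
\end{lemma}

\begin{proof}
Form the finite double complex
\begin{equation*}
C^p_k=\bigoplus_{|\sigma|=p}K_k[1/g_\sigma]\qquad(p\ge0,\ 0\le k\le n),
\end{equation*}
with the \v{C}ech differential in the direction $p$. Let $T$ be its total complex, in
which $C^p_k$ has cohomological degree $p-k$. For fixed $k$ the complex $C^\bullet_k$
computes the local cohomology of $K_k$ with support at the origin
\cite[Section 3.5]{BH}. As $K_k$ is projective over a polynomial ring in $n$ variables,
this cohomology vanishes in degrees $p<n$. The inequality $p-k<0$ implies $p<n$. Therefore
$H^{-k}(T)=0$ for all $k>0$.

By (1), the spaces $K^\sigma$ form a subcomplex $T'\subseteq T$. The projection onto the
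column $p=0$ is a map of complexes $T\to K$. Its restriction to $T'$ is surjective. The
kernel of this restriction has a finite filtration whose quotients are sums of shifts of
the complexes $K^\sigma$, $\sigma\ne\varnothing$, so it is exact by (2). Thus the
composition
\begin{equation*}
H^{-k}(T')\to H^{-k}(T)\to H_k(K)
\end{equation*}
is an isomorphism. For $k>0$ its middle term is zero, and so $H_k(K)=0$.
\end{proof}

\end{document}
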